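\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.8cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\pa}{\partial}
\newcommand{\la}{\lambda}
\newcommand{\lb}{\bar\lambda}
\newcommand{\e}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\RR}{\mathbb R}
\newcommand{\cP}{\mathcal P}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cE}{\mathcal E}
\newcommand{\step}[1]{\smallskip\noindent{\bf step #1}}

\title[Sharp soliton resolution for corotational wave maps]{Sharp soliton resolution and quantized rates for smooth corotational wave maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

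\begin{document}

\begin{abstract}
We study energy critical wave maps from $\RR^{1+2}$ into $\mathbb S^2$ in the corotational class,
$$\pa_t^2u-\pa_r^2u-\frac{\pa_ru}{r}+\frac{\sin 2u}{2r^2}=0,$$
for smooth data of any size which are constant outside a compact set. We prove that such a solution never forms more than one bubble, in finite or in infinite time, and we classify the scale $\la(t)$ of this bubble. Let $\sigma=T-t$ if the solution blows up at time $T$, and $\sigma=t$ if it is global. Then either
$$\la\sim\frac2e\,\sigma\,e^{-\sqrt{|\log\sigma|}},\qquad\mbox{or}\qquad \la\sim\frac{c\,\sigma^{\ell}}{|\log\sigma|^{\gamma_\ell}}$$
for an integer $\ell\ne1$ and an explicit $\gamma_\ell$, or $\la$ decays faster than every power. In finite time each of these behaviors occurs. As consequences, a solution with $u(t,\infty)=u(t,0)$ either scatters or blows up in finite time, and a solution with $|u(t,\infty)-u(t,0)|\ge2\pi$ always blows up.
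\end{abstract}

\maketitle

\section{Introduction}

\subsection{The wave map problem}

A wave map $U:\RR^{1+2}\to\mathbb S^2$ solves
$$\pa_t^2U-\Delta U=(|\nabla U|^2-|\pa_tU|^2)U.$$
This is the hyperbolic counterpart of the harmonic heat flow, and it has the same stationary solutions. Its conserved energy $\frac12\int|\pa_tU|^2+|\nabla U|^2$ is invariant under dilations of space-time, so the problem is energy critical.

\subsection{Corotational flows}

For $U=(\sin u\cos\vartheta,\sin u\sin\vartheta,\cos u)$ with $u=u(t,r)$ the equation becomes
\begin{equation}\label{wm}
\pa_t^2u-\pa_r^2u-\frac{\pa_ru}{r}+\frac{\sin 2u}{2r^2}=0,
\end{equation}
and the harmonic maps are $\pm Q_\la$, where $Q_\la(r)=Q(r/\la)$ and $Q(y)=2\arctan y$. We call a solution {\it smooth} if it extends to a $\mathcal C^\infty$ function which is odd in $r$. We call it {\it localized} if, for some $d\in\mathbb Z$,
$$(u,\pa_tu)(0,r)=(d\pi,0)\ \ \mbox{for large } r.$$
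A smooth solution stays smooth on its maximal interval of existence $[0,T)$ in the energy space, and it can only become singular at $r=0$, see \cite{STZ,Struwe}. We put
$$\sigma=T-t\ \ \mbox{if}\ T<\infty,\qquad \sigma=t\ \ \mbox{if}\ T=\infty.$$

The soliton resolution theorem was proved in \cite{DKMM} and \cite[Theorem 1]{JL}, after the partial results \cite{Struwe,CKLS}. For a finite energy solution with $u(t,0)=0$, it gives an integer $N\ge0$, signs $\iota_j=\pm1$ and continuous scales $\la_j(t)$ such that, as $t\to T$,
\begin{equation}\label{res}
\Big\|(u,\pa_tu)-\sum_{j=1}^N(\iota_jQ_{\la_j},0)-\mathbf u^*\Big\|_{\mathcal H}+\sum_{j=1}^N\frac{\la_j}{\la_{j+1}}\to0,\qquad\la_{N+1}=\sigma .
\end{equation}
Here $\|(v,\dot v)\|_{\mathcal H}^2=\int_0^\infty(\dot v^2+v_r^2+v^2/r^2)\,rdr$. If $T<\infty$, then $N\ge1$ and $\mathbf u^*$ is a fixed pair of finite energy whose first component vanishes at $r=0$. If $T=\infty$, then $\sum\iota_j=d$ and $\mathbf u^*(t)\in\mathcal H$ solves the linear equation
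$$\cP v=0,\qquad\cP=\pa_t^2-\pa_r^2-\frac1r\pa_r+\frac1{r^2}.$$
In particular its norm on $r\le t/2$ tends to zero. The case $N=0$ is scattering.

\subsection{The bubbling problem}

The resolution \eqref{res} leaves two questions open: how many bubbles are there, and what are their scales?

In the higher equivariance classes there are solutions with several bubbles, in infinite time \cite{J,HK} and in finite time \cite{JK,KP}. For \eqref{wm}, Rodriguez \cite{Rod} excluded two bubbles at the threshold energy, and the general question is raised in \cite{JL}. The numerical study of Bizo\'n, Chmaj and Tabor \cite{BCT} led to the conjecture that a singularity is the shrinking of a single copy of $Q$.

For the scale, the energy space allows a continuum of behaviors, in finite time \cite{KST,JLR} and in infinite time \cite{Pillai}. These examples have limited regularity or slowly decaying data. For smooth data, Rapha\"el and Rodnianski \cite{RR} found a stable blow up regime, whose constant was computed by Kim \cite{Kim}. For the harmonic heat flow, Rapha\"el and Schweyer \cite{RS} constructed the sequence of quantized rates predicted in \cite{BHK}. They suggested that their solutions should lead to a classification of the blow up dynamics near $Q$, and that the dispersive flows should have similar regimes. Such regimes were constructed by Jeong \cite{Jeong} for \eqref{wm}, and by Jendrej, Xu, Yuan and Zhao \cite{JXYZ} for Schr\"odinger maps. These constructions start from well prepared data, and they do not say what an arbitrary smooth solution does.

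\subsection{Statement of the result}

We answer both questions for smooth localized solutions, with no assumption on the energy.

\begin{theorem}[At most one bubble]\label{thm1}
Let $u$ be a smooth localized solution of \eqref{wm}. Then $N\le1$ in \eqref{res}. In particular, if $d=0$ then $u$ scatters or blows up in finite time, and if $|d|\ge2$ then $u$ blows up in finite time.
\end{theorem}

\begin{theorem}[Classification of the scale]\label{thm2}
Let $u$ be a smooth localized solution of \eqref{wm} with $N=1$. Then exactly one of the following holds as $t\to T\le\infty$.

\noindent(i) Universal rate:
$$\la_1(t)=\Big(\frac2e+o(1)\Big)\,\sigma\,e^{-\sqrt{|\log\sigma|}}.$$
(ii) Quantized rates: there are $c>0$ and an integer $\ell$, with $\ell\ge2$ if $T<\infty$ and $\ell\le0$ if $T=\infty$, such that
$$\la_1(t)=(c+o(1))\frac{\sigma^\ell}{|\log\sigma|^{\gamma_\ell}},\qquad\gamma_0=1,\quad\gamma_\ell=1+\frac1{|\ell-1|}\ \mbox{ for }\ell\neq0 .$$
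(iii) Flat rates: $\la_1(t)=O(e^{-n|\log\sigma|})$ for every $n$.
\end{theorem}

{\it Comments on the result:}

\smallskip
{\it 1. Finite time blow up.} By finite speed of propagation, localization plays no role when $T<\infty$. Hence every singularity of a smooth finite energy solution carries exactly the energy of $Q$, as conjectured in \cite{BCT}. The list of rates is sharp in this case. Rate (i) is that of \cite{RR,Kim}, the rates (ii) are those of \cite{Jeong}, and Appendix \ref{app} shows that (iii) occurs. The pure powers of \cite{KST} cannot come from smooth data. See also \cite{Kadar} on smooth singularities without quantization.

\smallskip
{\it 2. Global solutions.} A global solution with $|d|=1$ never converges to a fixed harmonic map. Either its bubble expands at the rate $\frac2e\,te^{-\sqrt{\log t}}$, with the same constant as for the stable collapse, or it concentrates in infinite time. The slowest possible concentration is $c/\log t$. We prove that the list contains all global behaviors, but we do not construct solutions realizing its entries when $T=\infty$.

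\smallskip
{\it 3. Earlier rigidity results.} Blow up rates have been classified for the supercritical heat equation by Mizoguchi \cite{Mizo}, for the critical (gKdV) equation near the soliton by Martel, Merle and Rapha\"el \cite{MMR}, and for the self-dual Chern--Simons--Schr\"odinger equation by Kim \cite{KimCSS}. The statement closest to Theorem \ref{thm2} is in \cite{JKKK}, which treats one-bubble blow up for the integrable Calogero--Moser equation. For the harmonic heat flow, higher equivariance classes are classified in \cite{KM,JeK}, and bubble trees are excluded in the corotational class in \cite{vdH,TKim}. See \cite{Shen} for the exclusion of multi-bubbles for radial critical waves in dimension three. Our proof has neither dissipation, a maximum principle nor integrability at its disposal.

\smallskip
{\it 4. Origin of the tools.} We work with the Bogomol'nyi variables, as in \cite{RoS,RR}, and with the virial identity of \cite{STZ}. Modulation equations with a logarithmic memory kernel appear in \cite{BHK,DPW,Pillai}. Exchanging the roles of $t$ and $r$ is a classical device for waves in one dimension. The rescaling at an extremal pair of points in section \ref{seclimit} follows Simon \cite{Simon}.

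\medskip
\noindent{\bf Notations:} We fix a smooth cut off $\chi$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, and we set $\chi_R=\chi(\cdot/R)$. We fix $\zeta\in\mathcal C^\infty_c(1,2)$ with $\zeta\ge0$ and $\int\zeta=1$, and we set $\zeta_h=h^{-1}\zeta(\cdot/h)$. Radial $L^2$ norms use the measure $rdr$. Implicit constants may depend on $u$ and on the fixed parameters of a statement, but not on the time or the scale at which we look at $u$.

\subsection{Strategy of the proof}

Let $\la\sim\la_1$ be the scale of the innermost bubble.

\smallskip\noindent\emph{(i) Incoming regularity.} Derivatives along $\pa_t+\pa_r$ obey scale invariant bounds up to time $T$. So the wave which falls on the bubble is smooth at every scale, although the outgoing wave need not be. It acts on the bubble through its slope $f(t)$ at the origin, which we call the forcing.

\smallskip\noindent\emph{(ii) Local regularity.} Three multiplier identities show that the local excess of energy is controlled by the past values of $\la$, up to an arbitrarily small loss in the exponent. This replaces the high order energies of \cite{RS,Jeong}, for which we would have no initial smallness.

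\smallskip\noindent\emph{(iii) The law for the scale.} Energy estimates in the variable $r$ justify the equation
$$\la''\Big(\log\frac2\la-\frac12\Big)+\int_0^\infty(\theta\la)'''(t-x)\log x\,dx-\frac{(\la')^2}{2\la}=f,$$
where $\theta$ cuts off the distant past. The error is small by a power.

\smallskip\noindent\emph{(iv) Limit dynamics.} To leading order the law reads $|\log\la|\,\la''=f$. A bubble which approaches $\la=0$ with nonzero speed must collapse. Hence a bubble cannot stay very small under a forcing of fixed size, whatever its sign. A second bubble would produce such a forcing, and this proves Theorem \ref{thm1}.

\smallskip\noindent\emph{(v) Quantization.} The forcing has an expansion in integer powers of $T-t$, or of $1/t$. This quantizes the exponent of $\la$. The feedback of $\la$ on the leading coefficient gives the power of the logarithm.

\smallskip
Sections \ref{secforce} to \ref{seclimit} carry out (i) to (iv) in this order. Section \ref{secexp} expands the forcing, and section \ref{secrates} proves Theorem \ref{thm2}.

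\section{The forcing of the inner bubble}\label{secforce}

From now on $u$ is smooth and localized, and $N\ge1$. Changing $u$ into $-u$ if needed, we assume $\iota_1=1$.

\subsection{Modulation}

By \eqref{res}, $u(t,\la_1(t)\cdot)\to Q$ in $H^1_{loc}(0,\infty)$. The implicit function theorem gives $T_0<T$ and a smooth function $\la$ on $[T_0,T)$ such that $\la/\la_1\to1$ and
\begin{equation}\label{orth}
\e=u-Q_\la\quad\mbox{satisfies}\quad\int\e(t,\la y)\zeta(y)\,dy=0 .
\end{equation}
We set
$$P=u_t,\quad W=u_r-\frac{\sin u}r,\quad V_\pm=P\pm W,\quad z=\cos u,\quad z_\la=\cos Q_\la,$$
and $D(t,\rho)=\int_0^\rho(P^2+W^2)\,rdr$. Equation \eqref{wm} gives
\begin{equation}\label{sys}
P_t=W_r+\frac{1+z}rW,\qquad W_t=P_r-\frac zrP,
\end{equation}
\begin{equation}\label{flux}
\pa_tD=\frac r2(V_+^2-V_-^2),\qquad\pa_rD=\frac r2(V_+^2+V_-^2).
\end{equation}
In particular $D$ decreases along incoming rays. Note that $|W|\le|v_r|+|v|/r$ for $v=u-Q_{\la_1}$. The local size of the solution is
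$$a(t_0,\rho)=\sup_{t_0-\rho<t<t_0}\Big(D(t,\rho)^{1/2}+\frac{\la(t)}\rho\Big).$$
A {\it window} is a pair $(t_0,\rho)\in\RR\times(0,\infty)$ with $T_0\le t_0-100\rho$ and $t_0\le T$. To {\it normalize} a window is to translate and dilate space-time so that it becomes $(0,1)$. This divides $\la$ by $\rho$ and preserves \eqref{wm}, $D$ and $a$.

\begin{lemma}\label{lemmod}
If $D(t,\rho)^{1/2}+\la(t)/\rho$ is small enough, then
\begin{equation}\label{mod}
\|\e\|_{L^\infty(r<\rho)}+\|\e/r\|_{L^2(r<\rho)}\lesssim D(t,\rho)^{1/2},\qquad|\la'|\lesssim\|P\|_{L^2(\la<r<2\la)},
\end{equation}
\begin{equation}\label{mod2}
\la'\int\zeta\sin Q\,dy=-\int\la P(t,\la y)\zeta(y)\,dy+O(D(t,\rho)).
\end{equation}
\end{lemma}

\begin{proof}
We have $\e_r-z_\la\e/r=W+O(\e^2/r)$, and $\e$ vanishes at some $r_1\in(\la,2\la)$. Hence
$$\e(r)=\int_{r_1}^r\frac{\sin Q_\la(r)}{\sin Q_\la(x)}\big(xW+O(\e^2)\big)\frac{dx}x .$$
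The kernel is $O(\min(r/x,x/r))$. Young's inequality and a continuity argument on intervals growing from $r_1$ give the bounds on $\e$. Differentiating \eqref{orth} gives $\int(\la P+\la'(\sin u+rW))\zeta\,dy=0$ with $r=\la y$, which implies the rest.
\end{proof}

\subsection{Incoming regularity}

\begin{lemma}\label{leminc}
Let $X=\pa_t+\pa_r$. Then $|X^ju|\lesssim_jr^{-j}$ on $[0,T)\times(0,\infty)$ for all $j\ge0$.
\end{lemma}

\begin{proof}
The energy bounds $\int|u_r\sin u|\,dr$, so $u$ is bounded. Moreover
$$(\pa_t-\pa_r)X(\sqrt r\,u)=r^{-3/2}\Big(\frac u4-\frac{\sin2u}2\Big).$$
Assume the claim up to order $j$. Then $|(\pa_t-\pa_r)X^{j+1}(\sqrt ru)|\lesssim r^{-j-3/2}$. At $t=0$ we have $|X^{j+1}(\sqrt ru)|\lesssim r^{-j-1/2}$. Integration from $(0,t+r)$ to $(t,r)$ gives the same bound at time $t$, and the claim at order $j+1$ follows.
\end{proof}

These bounds are preserved by normalization. We use them through the Landau--Kolmogorov inequality. If $H$ is a fixed smooth function, and $|H(u)|\le A\le1$ on the segment from $(t-r/2,r/2)$ to $(t,r)$, then
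\begin{equation}\label{LK}
|X^jH(u)|(t,r)\lesssim_{j,\delta}A^{1-\delta}r^{-j}\quad\mbox{for all }\delta>0 .
\end{equation}

\subsection{Definition of the forcing}

Let $\vp=\pi-u$. Then
$$\cP\vp=\frac{\cN(\vp)}{r^2},\qquad\cN(\vp)=\vp-\frac{\sin2\vp}2 .$$
The operator $\cP$ is the wave operator of $\RR^{1+2}$ acting on functions $v(t,r)e^{i\vartheta}$. Its forward inverse is
$$\cP^{-1}S(t,r)=\frac1{2\pi}\int_{t'<t}\int_0^\infty S(t',r')\int_0^{2\pi}\Gamma_+^{-1/2}\cos\vartheta\,d\vartheta\;r'dr'dt',$$
where $\Gamma=(t-t')^2-r^2-r'^2+2rr'\cos\vartheta$. Fix a smooth nondecreasing $\Theta$, equal to $0$ on $(-\infty,-20]$ and to $1$ on $[-10,\infty)$. To a window we attach
$$\theta=\theta_{t_0,\rho}=\Theta\Big(\frac{t-t_0}\rho\Big),\qquad v=\cP^{-1}\big(\pa_t(2\theta'\vp)-\theta''\vp\big),\qquad f(t)=f_{t_0,\rho}(t)=\pa_rv(t,0).$$
The function $f$ is the {\it forcing}. We measure it in the scale invariant norms
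$$\|f\|_j=\sum_{i\le j}\rho^{1+i}\sup_{|t-t_0|\le2\rho}|f^{(i)}(t)| .$$
When two windows are compared, the norm is that of the smaller one. Green's formula for $\theta\vp$ against a smooth odd function has no boundary term at $r=0$. Therefore, as distributions on $\{t<t_0,\ r>0\}$,
\begin{equation}\label{duh}
\theta\vp=v+\cP^{-1}\big(\theta\cN(\vp)/r^2\big).
\end{equation}

\begin{lemma}\label{lemforce}
Consider a normalized window with $A=a(0,100)$ small. Let $j\ge0$ and $\delta,c>0$.

\noindent(i) On $\{|t|,|r|\le2\}$, $v$ is a smooth odd solution of $\cP v=0$ with $\mathcal C^j$ norm $O(A^{1-\delta})$. In particular $\|f\|_j\lesssim A^{1-\delta}$. Moreover $|v|\le r\|f\|_0$ for $|t|+r\le2$.

\noindent(ii) If $c\le\rho_1\le1$ and $2\rho_1-2\le t_1\le0$, then in the norm $\|\cdot\|_j$
$$f_{t_1,\rho_1}(t)=f(t)-2\int\frac{(\theta-\theta_{t_1,\rho_1})\la(t')}{(t-t')^3}\,dt'+O(A^2).$$

\noindent(iii) Let $\Phi=-2\pa_r\int_0^\infty(\theta\la)(t-r\cosh x)\,dx$. Let $g\in\mathcal C_c^\infty((-2,0)\times(0,2))$, and let $[g]$ be the $\mathcal C^3(\RR^{1+2})$ norm of $ge^{i\vartheta}$. Then
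$$\Big|\iint(\vp-v-\Phi)g\,rdrdt\Big|\lesssim A^2[g],\qquad\Big|\iint\Phi g\,rdrdt\Big|\lesssim[g]\sup_{(-20,0)}\la .$$
\end{lemma}

\begin{proof}
\step{1} Moments of the nonlinearity. Let $q=\pi-Q_\la$. Its equation reads $\cN(q)=(rq-r^2q_r)_r$, so $\int_0^\infty\cN(q)dr=4\la$. Moreover $q\le\min(\pi,2\la/r)$, $\cN(q)\lesssim q^3$ and $|\cN(\vp)-\cN(q)|\lesssim|\e|(q^2+\e^2)$. By \eqref{mod}, for fixed $c'\in(0,50]$,
\begin{equation}\label{mom}
\int\chi_{c'}\cN(\vp)\,dr=4\la+O(A^2),\qquad\int_0^{100}|\cN(\vp)|\,r^2dr\lesssim A^2 .
\end{equation}

\step{2} Proof of (i) and (ii). Let $\omega$ be a cut off supported in $[-30,0)$ with bounded derivatives. Consider points with $|t|,|r|\le2$ and $t-t'\ge3|r|+c$ for $t'\in{\rm Supp}\,\omega$, where we may assume $c\le1$. Split the source with $\chi_{c/4}(r')$.

For $r'\le c/2$ we have $\Gamma\gtrsim1$. The kernel is smooth, and with all derivatives in $(t,r)$
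$$\frac1{2\pi}\int_0^{2\pi}\Gamma^{-1/2}\cos\vartheta\,d\vartheta=-\frac{rr'}2\big((t-t')^2-r^2\big)^{-3/2}+O(r'^3).$$
For $r'\ge c/4$ we use $X'\Gamma\le-2c$, where $X'=\pa_{t'}+\pa_{r'}$. A first derivative of $\Gamma_+^{-1/2}$ in $(t,r)$ is thus a smooth multiple of $X'\Gamma_+^{-1/2}$. We integrate by parts once for each derivative and apply \eqref{LK}, knowing that $|\vp|\lesssim A$ there. Together with \eqref{mom}, this gives in every $\mathcal C^j$
\begin{equation}\label{ker}
\cP^{-1}(\omega\vp)=O(A^{1-\delta}),\qquad\cP^{-1}\frac{\omega\cN(\vp)}{r^2}=-2r\int\frac{\omega\la(t')\,dt'}{((t-t')^2-r^2)^{3/2}}+O(A^2).
\end{equation}
The first estimate gives the bounds on $v$. The last claim of (i) follows from Poisson's formula $v=\frac{2r}\pi\int_{-1}^1f(t+rx)\sqrt{1-x^2}\,dx$ for the Euler--Poisson--Darboux equation. For (ii), subtract the identities \eqref{duh} for the two windows and take $\omega=\theta-\theta_{t_1,\rho_1}$.

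\step{3} Proof of (iii). Let $\psi$ be the backward solution of $\cP\psi=g$. For $t\ge-20$ it is supported in $r\le22$, and $\psi=r\psi_r(t,0)+O([g]r^3)$ with $|\psi_r(t,0)|\lesssim[g]$. By \eqref{duh} and \eqref{mom},
$$\iint(\vp-v)g\,rdrdt=\iint\theta\cN(\vp)\frac\psi r\,drdt=4\int\theta\la\,\psi_r(t,0)\,dt+O(A^2[g]).$$
We have $\cP\Phi=0$ for $r>0$, while $r\Phi$ and $-r^2\Phi_r$ tend to $2\theta\la$ as $r\to0$. By Green's formula the main term equals $\iint\Phi g\,rdrdt$.
\end{proof}

\section{Local regularity}

\subsection{Improvement of the local energy}

Energy which is explained neither by the bubble nor by the forcing leaves the window.

\begin{lemma}\label{lemimp}
Let $0<\gamma<1$ and let $A$ be small depending on $\gamma$. If a window satisfies
$$a(t_0,100\rho)\le A,\qquad\sup_{(t_0-100\rho,t_0)}\frac\la\rho+\|f\|_0\le A^{1+\gamma},$$
then $a(t_0,\rho/10)\le A^{1+\gamma/200}$.
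\end{lemma}

\begin{proof}
Normalize the window. Let $R=A^{\gamma/40}$, $h=R^5$ and $J=(-\frac34,-\frac12)$.

\step{1} The incoming wave is small. Let $-1\le t<0$ and $R/2\le r\le\frac12$. By \eqref{mod}, $\vp_t$ and $\vp_r$ are $O(A)$ in $L^2(R/2<r<1)$. So $\vp(t,r)$ differs by $O(A\sqrt{h/R})$ from a smooth average of $\vp$ over $(t-h,t)\times(r,r+h)$. By Lemma \ref{lemforce} (i) and (iii), this average is $O(h^{-6}A^{1+\gamma})$. Hence $|\vp|\lesssim AR^2$, and \eqref{LK} gives
\begin{equation}\label{insmall}
|\vp|+r|V_+|\lesssim AR\quad\mbox{for}\ -\tfrac34\le t<0,\ R\le r\le\tfrac12 .
\end{equation}
By \eqref{flux}, $\int_JrV_-^2dt\lesssim A^2$ for each $r\in[R,2R]$. Therefore
\begin{equation}\label{ann}
\int_J\int_R^{2R}(P^2+W^2)\,rdrdt\lesssim RA^2 .
\end{equation}

\step{2} Three multipliers. From \eqref{sys},
\begin{align}
\pa_t(r^2Pu_r)&=\tfrac12\pa_r\big(r^2(P^2+W^2)+2rW\sin u\big)-rP^2,\label{vir1}\\
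\pa_t(r^2PW)&=\tfrac12\pa_r\big(r^2(P^2+W^2)\big)-r\big((1+z)P^2-zW^2\big).\label{vir2}
\end{align}
Integrate \eqref{vir1} against $\chi_R\,drdt$ over $t\in J$. The terms at the ends of $J$ are $O(RA^2)$, because $\|\sin u\|_{L^2(r<2R)}\lesssim\la\sqrt{\log(R/\la)}+RA\lesssim RA$. The terms with $\chi_R'$ are bounded by \eqref{insmall} and \eqref{ann}. Thus
\begin{equation}\label{m1}
\int_J\int_0^RP^2\,rdrdt\lesssim RA^2 .
\end{equation}

Next let $H=r^4/(\la^2+r^2)^2$. It satisfies $rH_r=2(1+z_\la)H$ and $r|H_t|\lesssim|\la'|\lesssim A$. Integrate \eqref{vir2} against $\chi_RH\,drdt$. Since $z=z_\la+O(A)$, the bulk term is $-\iint\chi_RH(2(1+z_\la)P^2+W^2)\,rdrdt+O(A^3)$. Thus
\begin{equation}\label{m2}
\int_J\int_\la^RW^2\,rdrdt\lesssim RA^2 .
\end{equation}

Finally $\e_r-z\e/r=W+O(\e^2/r)$ and $\e_t=P+\la'\la^{-1}\sin Q_\la$. So \eqref{sys} and \eqref{mod} give
$$\frac d{dt}\int\chi_\la P\e\,rdr=-\int\chi_\la W^2rdr+O\big(\|P\|^2_{L^2(r<2\la)}+A\|W\|_{L^2(\la<r<2\la)}+A^3\big).$$
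The integral on the left is $O(\la A^2)$. With \eqref{m1} and \eqref{m2} we get $\int_JD(t,R)\,dt\lesssim\sqrt RA^2$.

\step{3} Conclusion. Choose $t_1\in J$ with $D(t_1,R)\lesssim\sqrt RA^2$, and let $r(t)=\min(R+t-t_1,\frac12)$. By \eqref{flux} and \eqref{insmall}, $\frac d{dt}D(t,r(t))\le rV_+^2\lesssim RA^2$. Hence $a(0,\frac1{10})\lesssim R^{1/4}A=A^{1+\gamma/160}$.
\end{proof}

\subsection{Descent to small scales}

\begin{lemma}\label{lemdesc}
Let $0<\delta<\frac1{10}$ and $K\ge1$, and let $A$ be small depending on them. Consider a normalized window with $a(0,100)\le A$. Assume that, for some $s\in(0,1]$ and $m,A'\in[0,A]$,
$$\la(-x)\le K\big(ms(1+x/s)^{3/2}+A'x^3\big)\quad\mbox{for }0<x<100 .$$
Then
$$a(0,100s)\lesssim(m+As)^{1-\delta},\qquad\|f_{0,s}-f_{0,1}\|_1\lesssim m+sA'+sA^{3/2}.$$
\end{lemma}

\begin{proof}
For $s\le x\le100$ put $B(x)=Ax+\min(A,m\sqrt{x/s})$. Then $B$ increases and $B(x)/x$ decreases. Since $|\la'|\lesssim A$, we have $\sup_{(-x,0)}\la\lesssim xB(x)$. We claim that $a(0,x)\le B(x)^{1-\delta}$.

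This is clear for $x\ge\frac1{10}$. Let $x<\frac1{10}$, and assume the claim for all radii $\ge1000x$. Apply Lemma \ref{lemforce} (ii) along dyadic radii $y$ from $1$ down to $10x$:
$$\|f_{0,10x}\|_0\lesssim xA^{1-\delta/4}+\sum_y\frac xyB(y)\lesssim B(x)^{1-\delta/4}.$$
Here we used $B(y)\le B(y)^{1-\delta/4}\le(yB(x)/x)^{1-\delta/4}$. Lemma \ref{lemimp} applies to the window $(0,10x)$, with $B(1000x)^{1-\delta}$ in place of $A$ and $\gamma=\delta/2$. It gives the claim at $x$.

The first estimate follows. The same sum down to the radius $s$ gives
$$\|f_{0,s}-f_{0,1}\|_1\lesssim\sum_y\frac sy\big(m\sqrt{y/s}+A'y^2+B(y)^{2-2\delta}\big),$$
and $B(y)^{2-2\delta}\lesssim(Ay)^{3/2}+m\sqrt{y/s}$.
\end{proof}

\section{The law for the scale}

For a normalized window and a function $\mu(t)$, we define
$$\cL\mu(t)=\int_0^\infty\mu'(t-x)\log x\,dx,\qquad\cR[\mu]=\mu''\Big(\log\frac2\mu-\frac12\Big)+\cL(\theta\mu)''-\frac{\mu'^2}{2\mu}-f .$$

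\begin{proposition}[Comparison with the reduced equation]\label{proplaw}
There are absolute constants $\delta_0,\gamma_1\in(0,\frac1{10})$ with the following property. Let $K\ge1$, let $m$ be small depending on $K$, and let $L=|\log m|$. Consider a normalized window with
$$a(0,100)\le m^{1-\delta_0},\qquad\la\le Km\ \mbox{ on }(-21,0),\qquad\la\ge m/K\ \mbox{ on }(-1,0).$$
(i) Let $\|\mu\|_{\mathcal C^3(-21,0)}\le Km$, with $\mu\ge m/K$ on $(-1,0)$. Then on $(-\frac14,0)$, $\la-\mu$ differs from an affine function by
$$O\Big(\frac1L\sup_{(-1/2,0)}|\cR[\mu]|+\frac1L\sup_{(-21,0)}|\la-\mu|+m^{1+\gamma_1}\Big).$$
(ii) If $\|f\|_1\le KmL$, then on $(-\frac14,0)$, $\la$ differs by $O(m/L)$ from a solution of $L\mu''=f$.
\end{proposition}

\begin{proof}
Part (ii) follows from (i). Indeed, choose $\mu\asymp m$ with $\|\mu\|_{\mathcal C^3}\lesssim m$ and $L\mu''=f$ on $(-1,0)$. Then $\cR[\mu]=O(m)$.

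To prove (i), let $\gamma_*$ be a small absolute constant, and set
$$\delta_0=\frac{\gamma_*}{100},\quad\gamma_1=\frac{\gamma_*}4,\quad A=m^{1-\delta_0},\quad\eta=m^{\gamma_*},\quad h=\eta^3,\quad R=\eta^7 .$$
A function is {\it negligible} if its $L^1(-\frac12,0)$ norm is $O(m\eta^{1/4})$. For $\gamma_*$ small, this covers terms of size $\sqrt\eta A^2/m$, $hA^3/m^2$, $\eta A^{1-\delta_0}$, and $A^2\eta^{-C}$ with $C$ absolute. We write
$$Y=\frac r{\la^2+r^2}=\frac{\sin Q_\la}{2\la},\quad\mbox{so that}\quad\e_t=P+2\la'Y,\quad rY_r=z_\la Y,\quad rY_t=-\frac{\la'}{2\la}\sin^2Q_\la .$$
In steps 1 and 2, $\|\cdot\|$ is the norm of $L^2(\RR,dt)$.

\step{1} Oscillations in time away from the core. Let $\omega(t)$ be a cut off supported in $(-1,0)$, equal to $1$ on $(-\frac34,-\eta)$, with $|\omega'|\lesssim1/\eta$. Let $U_\pm=\omega\sqrt r\,V_\pm$. On $\eta^3\le r\le1$ we have $|1+z|\lesssim\vp^2\le r$. So \eqref{sys} gives
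$$\pa_rU_\pm=\pm\pa_tU_\pm-\frac{U_\mp}{2r}+F_\pm,\qquad\int_{\eta^3}^1\big(\|U\|^2+\eta^2\|F\|^2\big)dr\lesssim A^2 .$$
Take the Fourier transform in $t$, with dual variable $\xi$, and let $S=\hat U_+\overline{\hat U_-}$. Up to errors $O(|\hat U||\hat F|)$, we have $\pa_r|\hat U|^2=-\frac2r{\rm Re}\,S$ and $\pa_r{\rm Im}\,S=2\xi\,{\rm Re}\,S$. Since $2|S|\le|\hat U|^2$, it follows that
$$\pa_r(\sqrt r|\hat U|)\ge-C\sqrt r|\hat F|,\qquad\Big|\pa_r\Big(|\hat U|^2+\frac{{\rm Im}\,S}{\xi r}\Big)\Big|\lesssim\frac{|\hat U|^2}{|\xi|r^2}+|\hat U||\hat F|\ \ \mbox{if }|\xi|r\ge1 .$$
Split functions of $t$ into low and high frequencies at $|\xi|=\eta^{-2}$. Integrate the second inequality between $\eta^2$ and $r'$, and average over $r'\in[\eta/2,\eta]$. This gives $\|U_{high}(\eta^2)\|^2\lesssim A^2/\eta$. The first inequality then gives $r\|U_{high}(r)\|^2\lesssim\eta A^2$ for $\eta^3\le r\le\eta^2$.

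Choose $r_1\in[\eta^3,2\eta^3]$ with $r_1\|U(r_1)\|^2\lesssim A^2$, and put $\beta=(r_1\omega P(\cdot,r_1))_{low}$. Then $\|\beta\|\lesssim A$ and $\|\beta'\|\lesssim\eta^{-2}A$. By \eqref{sys}, $\int_{r_1}^1\|\pa_r(\omega W)_{low}\|^2rdr\lesssim\eta^{-4}A^2$. Hence $r_1\|(\omega W)_{low}(r_1)\|\lesssim\eta|\log\eta|^{1/2}A$. We conclude that
\begin{equation}\label{atr1}
p=\omega P-\beta Y\ \mbox{ and }\ w=\omega W\quad\mbox{satisfy}\quad r_1\big(\|p(r_1)\|+\|w(r_1)\|\big)\lesssim\sqrt\eta A .
\end{equation}

\step{2} Propagation into the core. In this step, extend $\la$ by constants outside $(-1,0)$, and set $z=z_\la$ there. Then
\begin{align*}
w_r+\frac{1+z}rw&=p_t+G_1,& G_1&=\pa_t(\beta Y)-\omega'P,\\
p_r-\frac zrp&=w_t+G_2,& G_2&=\frac{z-z_\la}r\beta Y-\omega'W .
\end{align*}
We have $\int_0^{r_1}r\|G\|\,dr\lesssim r_1\eta^{-2}A+A^2L\lesssim\eta A$. The quantity $\cE=r^2(\|p\|^2+\|w\|^2)$ satisfies
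$$\tfrac12\cE'=r\int\big((1+z)p^2-zw^2\big)dt+O(r\|G\|\sqrt\cE).$$
The first term is at least $-\cE/r$. It is nonnegative for $r\ge2Km$, where $z\le0$. Integrating from $r_1$ inwards and using \eqref{atr1}, we get
$$\|p(r)\|+\|w(r)\|\lesssim\frac{\sqrt\eta A}r\Big(1+\frac mr\Big)\quad\mbox{for }r\le r_1 .$$
Now \eqref{mod2} gives $\|\beta+2\omega\la'\|\lesssim\sqrt\eta A$. Also $\omega\e_t=p+(\beta+2\omega\la')Y$. On the time interval $(-\eta,0)$ we only use $D\le A^2$. We obtain
\begin{equation}\label{core}
\int_{-3/4}^0\int_0^{2R}(|\e_t|+|W|)\sin^2Q_\la\,drdt+\sup_{0<x\le2h}\int_{-2/3}^0|\la'(t)-\la'(t-x)|\,dt\lesssim\sqrt\eta A .
\end{equation}

\step{3} The value of $W$ at $r\sim R$, seen from inside. By \eqref{sys},
\begin{equation}\label{momentum}
rYW=\pa_t\int_0^rPY\,xdx-\int_0^rPY_t\,xdx-\int_0^r(z-z_\la)WY\,dx .
\end{equation}
Let $R\le r\le2R$. The last term is negligible by \eqref{core}, since $|z-z_\la|\lesssim A\sin Q_\la+A^2$. In the other two we insert $P=\e_t-2\la'Y$ and use
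$$\int_0^rY^2xdx=\log\frac r\la-\frac12+O\Big(\frac{m^2}{R^2}\Big).$$
By \eqref{core}, the second term on the right of \eqref{momentum} is $-\la'^2/\la$ up to a negligible error. For the first term we write $\int_0^r\e_tYxdx=\pa_t\int_0^r\e Yxdx+O(A^2)$, where $\int_0^r\e Yxdx=O(AR)$.

Let $\langle\cdot\rangle$ denote the average against $\zeta_R(r)dr$. Convolve \eqref{momentum} in time with $\zeta_h$. Since $AR/h^2=\eta A$, we get up to negligible terms
$$\langle\zeta_h*W\rangle=-2\zeta_h'*\Big(\la'\big(\langle\log r\rangle-\tfrac12-\log\la\big)\Big)-\zeta_h*\frac{\la'^2}\la .$$
Let $\lb=\zeta_h*(\theta\la)$. For $0\le x\le2h$,
$$\log\la(t-x)=\log\lb(t)+\frac{\la(t-x)-\lb(t)}{\lb(t)}+O\Big(\frac{h^2A^2}{m^2}\Big).$$
The middle term is $O(hA/m)$. By \eqref{core}, we may replace $\la'(t-x)$ by $\lb'(t)$ in its contribution. Hence, up to negligible terms, $\zeta_h'*(\la'\log\la)=\lb''\log\lb+\lb'^2/\lb$, and likewise $\zeta_h*(\la'^2/\la)=\lb'^2/\lb$. Therefore
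\begin{equation}\label{inner}
\langle\zeta_h*W\rangle=-2\lb''\big(\langle\log r\rangle-\tfrac12-\log\lb\big)+\frac{\lb'^2}\lb+\mbox{negligible}.
\end{equation}

\step{4} The same value, seen from outside. For $r\sim R$ we have $W=-(\pa_r+\frac1r)\vp+O(A^3R^{-4})$. By Lemma \ref{lemforce} (iii), we may replace $\vp$ by $v+\Phi$ in $\langle\zeta_h*W\rangle$, with an error $O(A^2\eta^{-C})$. The function $v$ contributes $-2f+O(hA^{1-\delta_0})$. Since $|\lb'''|\lesssim A/h^2$, the function $\Phi$ contributes the average of
$$2\int_0^\infty\lb''(t-r\cosh x)\,dx=2\int_r^\infty\lb'''(t-x)\,{\rm arcosh}\frac xr\,dx=2\lb''\log\frac2r+2\cL\lb''+O(\eta A).$$
Comparing with \eqref{inner}, we find that
\begin{equation}\label{law}
\lb''\Big(\log\frac2\lb-\frac12\Big)+\cL\lb''-\frac{\lb'^2}{2\lb}-f\quad\mbox{is negligible.}
\end{equation}

\step{5} Inversion. Let now $w=\lb-\theta\mu$ and $n(x)=\|w''\|_{L^1(-x,0)}$. Then $\|w\|_\infty\lesssim m$ and $|w'''|\lesssim mh^{-3}$. Subtracting $\cR[\mu]$ from \eqref{law} gives
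$$\frac L2|w''|\le|\cL w''|+|\cR[\mu]|+C\Big(|w|+|w'|+\frac{w'^2}m\Big)+\mbox{negligible}.$$
Let $\frac14\le x<y\le\frac12$. On $(-x,0)$ we have $\sup|w'|\lesssim\|w\|_\infty+n(x)$. An integration by parts gives the same bound for $m^{-1}\int_{-x}^0w'^2$.

Split the kernel $\log s$ of $\cL$ with $\chi(2s/(y-x))$. In the far part we integrate by parts three times, which gives $O((y-x)^{-3}\|w\|_\infty)$. In the near part, the range $s<h^5$ gives $O(mh)$. On the range $s>h^5$ we integrate by parts once. This leaves the convolution of $w''$ with a measure supported in $[0,y-x]$ of mass at most $C_0|\log h|=3C_0\gamma_*L$, where $C_0$ is absolute. For $\gamma_*$ small, and then $m$ small,
$$n(x)\le\frac{n(y)}{16}+\frac C{L(y-x)^3}\Big(\|w\|_\infty+\sup_{(-1/2,0)}|\cR[\mu]|+m\eta^{1/4}\Big).$$
Iteration along $x_i=\frac12-2^{-i-2}$ bounds $n(\frac14)$ by $C/L$ times the bracket. Since $|\lb-\theta\la|\lesssim hA$, this proves (i).
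\end{proof}

\section{Limit dynamics and proof of Theorem \ref{thm1}}\label{seclimit}

\subsection{Compactness of the scale}

Let $t_k\in\RR$, $\rho_k>0$, $m_k\to0$ and $L_k=|\log m_k|$. We study
$$\la_k(x)=\frac{\la(t_k+\rho_kx)}{m_k\rho_k}.$$
Here and below, the subscript $k$ always indexes a sequence.

\begin{definition}
Let $J$ be an open interval and $F\in\mathcal C(J)$. The sequence is {\it $\delta$-admissible on $J$ with force $F$} if the following holds for every compact $J'\subset J$ and every small $s>0$. For $k$ large and $x\in J'$, $(t_k+\rho_kx,s\rho_k)$ is a window. If $f$ denotes its forcing, then uniformly in $x\in J'$
$$\la_k(x)\lesssim1,\qquad a(t_k+\rho_kx,100s\rho_k)\lesssim m_k^{1-\delta},\qquad\|f\|_1\lesssim m_kL_k,$$
$$\frac{\rho_k}{m_kL_k}f(t_k+\rho_k\,\cdot)\to F\quad\mbox{uniformly on }[x-2s,x+2s].$$
\end{definition}

\begin{proposition}\label{proplimit}
Let $\delta_1=\delta_0/8$, and consider a $\delta_1$-admissible sequence on $J$ with force $F$. Assume that $x_k\to x_*\in J$ and $\liminf\la_k(x_k)>0$. Then there is a solution of $\mu''=F$ with $\mu(x_*)>0$ such that, along a subsequence, $\la_k\to\mu$ locally uniformly on the component $J_0$ of $\{\mu>0\}$ containing $x_*$. Moreover:

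\noindent(i) if the right endpoint $x_0$ of $J_0$ belongs to $J$, then $\mu'(x_0)=0$;

\noindent(ii) if $F=0$, then $J_0=J$.
\end{proposition}

\begin{proof}
We first record how to zoom in on a $\delta$-admissible sequence. Let $y_k$ stay in a compact subset of $J$. Let $s_k\to0$ and $h_k\gtrsim s_k^{3/2}$, and put $m_k'=m_kh_k/s_k$. Assume that $m_k'\lesssim m_k^{1-\delta}$ and that
\begin{equation}\label{hist}
\la_k(x)\lesssim h_k\big(1+|x-y_k|/s_k\big)^{3/2}
\end{equation}
on a left neighborhood of $y_k$ of fixed length. Apply Lemma \ref{lemdesc} with $A\asymp m_k^{1-\delta}$ and $A'=0$. Since $m_k'\gtrsim m_k\sqrt{s_k}$, the window $(t_k+\rho_ky_k,s_k\rho_k)$ satisfies
\begin{equation}\label{zoom}
a(t_k+\rho_ky_k,100s_k\rho_k)\lesssim(m_k')^{1-2\delta},\qquad\|f\|_1\lesssim s_km_kL_k+m_k'=o(m_k'|\log m_k'|).
\end{equation}
If \eqref{hist} holds on both sides of $y_k$, then $\la_k(y_k+s_k\cdot)/h_k$ is therefore $2\delta$-admissible on $\RR$ with force $0$. In each application below, $\la_k$ varies by at least $h_k/2$ over a distance $O(s_k)$. So the condition $m_k'\lesssim m_k^{1-\delta}$ follows from \eqref{mod}.

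\step{1} Convergence under a modulus of continuity. Let $\delta\le\delta_0/2$, and assume that on compact subsets of $J$
\begin{equation}\label{hold}
\la_k(x)\le2\la_k(x')+C|x-x'|^{1/2}.
\end{equation}
If $\la_k\ge c$ at a point, then $\la_k\ge c/4$ on a neighborhood whose size depends only on $c$ and on the compact set. By Proposition \ref{proplaw} (ii), on a smaller neighborhood of this kind, $\la_k$ is within $o(1)$ of a solution of $\mu''=F$. We extract a subsequence which converges near $x_*$. The convergence then spreads in finitely many steps to any compact subset of $J_0$.

\step{2} Proof of \eqref{hold} for $\delta\le\delta_0/4$. Let $J'\subset J$ be a compact interval, and let
$$H_k=\sup_{x\ne x'\in J'}{\rm dist}(x,\pa J')\frac{\la_k(x)-2\la_k(x')}{|x-x'|^{1/2}}.$$
Assume that $H_k\to\infty$ along a subsequence. The supremum is attained at a pair $(y_k,y_k')$. Put $s_k=|y_k-y_k'|$, $h_k=\la_k(y_k)$ and $d_k={\rm dist}(y_k,\pa J')$. Then $H_k\sqrt{s_k}\le d_kh_k$, so $s_k/d_k\to0$ and $h_k\gg\sqrt{s_k/d_k}$.

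By maximality, $\la_k(x)\le2h_k+2h_k(|x-y_k|/s_k)^{1/2}$ for $|x-y_k|\le d_k/2$. Further away this bound holds because $\la_k\lesssim1$. So the functions $\la_k(y_k+s_k\cdot)/h_k$ are $2\delta$-admissible on $\RR$ with force $0$. They also satisfy \eqref{hold}, again by maximality. By step 1 they have an affine limit, which equals $1$ at $0$ and grows at most like $|x|^{1/2}$. Hence they tend to $1$ locally uniformly on $\RR$. This contradicts $\la_k(y_k')\le h_k/2$.

\step{3} Proof of (i) for $\delta\le\delta_0/4$. Assume that $\mu'(x_0)<0$. Let $y_n$ be the first point to the right of $x_*$ where $\la_k=2^{-n}$, and let $s_n=y_n-y_{n-1}$. These depend on $k$. Consider the property
$$(P_n)\qquad y_n\mbox{ exists},\qquad\Big|\frac{s_n}{s_{n-1}}-\frac12\Big|\le\frac1{20},\qquad\la_k\le2^{2-n}\ \mbox{on }[y_{n-1},y_n].$$
Fix $n_0$ large. For each fixed $n\ge n_0$, $(P_n)$ holds when $k$ is large. As long as these properties hold, $y_n+s_n$ stays in a small compact neighborhood of $x_0$. On this neighborhood $\la_k$ has a positive minimum. So there is a first $n=n(k)\ge n_0$ for which $(P_{n+1})$ fails, and $n(k)\to\infty$.

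Let $y'\le y_n+s_n$ be maximal such that $2^{-n-1}\le\la_k\le2^{1-n}$ on $[y_n,y']$. For $n_0\le j\le n$ we have $2^{n-j}\le(s_j/s_n)^{3/2}$. Hence $2^{-n}\gtrsim s_n^{3/2}$, and \eqref{hist} holds with height $2^{-n}$ and scale $s_n$ at every point of $[y_{n-1},y']$. Also $\la_k\asymp2^{-n}$ on $[y_{n-2},y']$. We apply \eqref{zoom} and Proposition \ref{proplaw} (ii) on a bounded number of overlapping windows. They show that $\la_k$ is affine up to $o(2^{-n})$ on $[y_{n-1},y']$. Thus
$$\la_k(x)=2^{-n}\Big(1-\frac{x-y_n}{s_n}+o(1)\Big)\quad\mbox{on }[y_{n-1},y'].$$
By the definition of $y'$, this implies $(P_{n+1})$, a contradiction.

\step{4} Proof of (ii). By step 3 it remains to exclude $\mu=\beta(x-x_0)$ with $\beta>0$ and $x_0\in J$. In that case
\begin{equation}\label{kink}
\la_k\to\beta(x-x_0)_+\quad\mbox{locally uniformly on }J.
\end{equation}
Otherwise $\la_k$ would be bounded from below along points tending to some $y\le x_0$. The corresponding limit would have no zero to the right of $y$, by step 3, and it would coincide with $\mu$ beyond $x_0$. This is impossible.

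Fix $n_0$ large, and let $s_{n_0}=2^{-n_0}/\beta$ and $y_{n_0}=x_0+s_{n_0}$. For each $k$ take a longest chain $(y_j,s_j)_{n_0\le j\le n}$ such that
$$\sup_{|x|\le10}\big|2^j\la_k(y_j+s_jx)-(1+x)_+\big|\le\frac1{100},\qquad\Big|\frac{s_j}{s_{j-1}}-\frac12\Big|+\Big|\frac{y_{j-1}-y_j}{s_{j-1}}-\frac12\Big|\le\frac1{20},$$
the second condition being required for $j>n_0$. Then $n$ is finite since $\la_k>0$, and $n\to\infty$ by \eqref{kink}. As in step 3, \eqref{hist} holds with height $2^{-n}$ and scale $s_n$, now on both sides of $y_n$. So $2^n\la_k(y_n+s_n\cdot)$ is $2\delta_1$-admissible on $\RR$ with force $0$.

By steps 1 to 3 and the proof of \eqref{kink}, a subsequence converges locally uniformly to some $\beta'(x-x_0')_+$. This limit is within $\frac1{100}$ of $(1+x)_+$ on $[-10,10]$. Put $s_{n+1}=s_n/(2\beta')$ and $y_{n+1}=y_n+s_nx_0'+s_{n+1}$. This extends the chain for $k$ large, a contradiction.
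\end{proof}

\subsection{A forced bubble cannot stay small}

\begin{lemma}\label{lemnondeg}
Let $\delta_2=\delta_1/3$. Consider windows $(t_k,\rho_k)$ with forcings $f_k$, and let $c_k=\rho_k|f_k(t_k-\rho_k)|$. Assume that
$$c_k\to0,\qquad\|f_k\|_1\lesssim c_k,\qquad a(t_k,100\rho_k)\lesssim c_k^{1-\delta_2}.$$
Then $\displaystyle\sup_{(t_k-100\rho_k,t_k)}\frac\la{\rho_k}\gtrsim\frac{c_k}{|\log c_k|}$ for $k$ large.
\end{lemma}

\begin{proof}
Normalize the windows and drop the index $k$. Let $A'=c/|\log c|$, and assume that $\sup\la=o(A')$ along a subsequence. Let $t_*$ maximize $\la(t)-A'|t+1|^3$ on $[-\frac32,-\frac12]$, and let $\la_*=\la(t_*)$. Then $A'|t_*+1|^3\le\la_*$, so $t_*\to-1$. Moreover
\begin{equation}\label{touch}
\la(t)\le\la_*+A'\big(|t+1|^3-|t_*+1|^3\big)\lesssim\la_*+A'|t-t_*|^3\quad\mbox{on }(-100,0).
\end{equation}

Define small numbers $m$ and $s$ by $m^2L=c\la_*$ and $\la_*=ms$, where $L=|\log m|$. Then $cs=mL$. From $\la_*=o(A')$ we get $m=o(A')$ and $s\to0$. Since $L\lesssim|\log(cs)|$, we also have $A's^3/\la_*=sL/|\log c|\to0$. So the first bound in \eqref{touch} gives
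$$\la(t_*+sx)\le(1+o(1))\la_*\quad\mbox{locally uniformly in }x\in\RR .$$

For bounded $x$, Lemma \ref{lemforce} (ii) shows that the forcing of the window $(t_*+sx,\frac14)$ is $f+o(c)$. We apply Lemma \ref{lemdesc} to this window, using \eqref{touch}. At radii comparable to $s$, the local size is then $O((cs)^{(1-\delta_2)^2})=O(m^{1-\delta_1})$, and the forcing differs from $f$ by $o(cs)$ in $\|\cdot\|_1$.

Hence, along a subsequence, $\la(t_*+s\,\cdot)/\la_*$ is $\delta_1$-admissible on $\RR$ with constant force $\pm1$. Its limit $\mu$ has a local maximum equal to $1$ at $x=0$. Thus $\mu=1-x^2/2$, which contradicts Proposition \ref{proplimit} (i).
\end{proof}

\subsection{Proof of Theorem \ref{thm1}}

Assume that $N\ge2$. Let $t_k\to T$ and $\Lambda_k=\la_2(t_k)=o(\sigma(t_k))$. By \eqref{res}, $\|u_t\|_{L^2(r<\Lambda_k)}\to0$ uniformly on $[t_k-\Lambda_k,t_k]$. So on this interval
$$u(t,\Lambda_k\cdot)-u(t_k,\Lambda_k\cdot)\to0\quad\mbox{in }L^2(r<1).$$
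Since $\la_2$ is continuous, \eqref{res} forces $\la_2/\Lambda_k\to1$ uniformly on the interval.

Fix a small $\eta>0$, and normalize the windows $(t_k,\eta\Lambda_k)$. By \eqref{res}, as $k\to\infty$,
$$\sup_{(-100,0)}\la\to0,\qquad\limsup a(0,100)\lesssim\eta,\qquad\vp\to-\iota_2Q(\eta r)\ \mbox{ in }L^1_{loc}.$$
The free wave $v$ depends linearly on $\vp$, and $v=r$ on $|t|\le2$ when $\vp=r$. We have $Q(\eta r)=2\eta r+O(\eta^3)$ as smooth odd functions. The bounds of Lemma \ref{lemforce} (i) upgrade the weak convergence of $v$ to smooth convergence. So $f$ converges in $\mathcal C^1$ to a function of the form $-2\iota_2\eta+O(\eta^3)$.

Now let $\eta=\eta_k$ tend to $0$ slowly. We obtain windows which satisfy the assumptions of Lemma \ref{lemnondeg} with $c_k\sim2\eta_k$, and on which $\sup\la/\rho_k\le\eta_k^2$. This is a contradiction, so $N\le1$. The other claims follow from $\sum\iota_j=d$ when $T=\infty$. \qed

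\section{Expansion of the forcing}\label{secexp}

From now on $N=1$. If $T=\infty$, then $d=1$, and we translate time so that $\vp=0$ for $t-r\le1$. This does not affect Theorem \ref{thm2}. We use the variables
$$\tau=|\log\sigma|,\qquad b=\frac\la\sigma,$$
and we consider functions of $\tau$ on $[\tau_0,\infty)$, with $\tau_0$ a large integer. We define a variable $y$, monomials $\Pi_n$ and reference windows $(t_\tau,\rho_\tau)$ by
$$\begin{array}{llll}
y=T-t,\quad&\Pi_n=y^{n-1},\quad&(t_\tau,\rho_\tau)=(T,e^{-\tau})&\mbox{if }T<\infty,\\[2pt]
y=1/t,&\Pi_n=y^{n+1},&(t_\tau,\rho_\tau)=(e^\tau,e^\tau/400)\quad&\mbox{if }T=\infty .
\end{array}$$
Let $\theta_\tau$ and $f_\tau$ be the cut off and the forcing of the reference window. On this window $\|\Pi_n\|_1\asymp e^{-n\tau}$, and error terms for $f_\tau$ are measured in $\|\cdot\|_1$. By \eqref{res}, $a(t_\tau,100\rho_\tau)\to0$. We put
$$\bar a(\tau)=a(t_\tau,\rho_\tau/10).$$
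A bounded function $A(\tau)>0$ is {\it tempered} if $A(\tau')\lesssim e^{\tau'-\tau}A(\tau)$ for all $\tau'\ge\tau-1$.

\subsection{Contribution of the past}

\begin{lemma}\label{lempast}
Let $A$ be tempered with $\bar a\lesssim A$. Then for $\tau$ large, $a(t_\tau,100\rho_\tau)\lesssim A(\tau)$ and
\begin{equation}\label{past}
f_\tau(t)=-2\int_{T_0}^T\frac{(1-\theta_\tau)\la(t')}{(t-t')^3}\,dt'+\Pi_1\sum_{\tau_0\le i\le\tau-3}e^i\Psi_i(e^iy)+O(A(\tau)^2).
\end{equation}
The functions $\Psi_i$ do not depend on $\tau$, and $\|\Psi_i\|_{\mathcal C^j}\lesssim_jA(i)^2$ on $[-\frac18,\frac18]$ if $T<\infty$, and on $[0,\frac18]$ if $T=\infty$. In the latter case $\Psi_i(0)=0$.
\end{lemma}

\begin{proof}
For $T<\infty$, the first claim holds because $A$ is tempered. Formula \eqref{past} is obtained by summing Lemma \ref{lemforce} (ii) over the radii $e^{-i}$. The initial term is smooth near $T$, and we put it into $\Psi_{\tau_0}$. Now let $T=\infty$.

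\step{1} Energy estimate in $r$. For $q\ge2p$ and $p$ large, let
$$\cE(r)=\int_{p+r}^{q-r}\big(r^2\vp_r^2+r^2\vp_t^2+\vp^2\big)dt .$$
We have $(r\pa_r)^2\vp-r^2\vp_{tt}=\frac12\sin2\vp$. The boundary terms in $\cE'$ are nonpositive, so
$$r\cE'\le2\int r^2\vp_t^2\,dt+4\int|r\vp_r\vp|\,dt\le2\cE .$$
By \eqref{mod} and $\bar a\lesssim A$, there is $r_1\in[\frac p{8000},\frac p{4000}]$ with $\cE(r_1)\lesssim p(q/p)^CA(\log p)^2$. With a larger $C$, the same bound therefore holds for all $r\ge r_1$.

Take $[p,q]=[t/4,2t]$. Integrating in $dr/r$, we bound the mean of $D(\cdot,t/3)$ over $[2t/3,t]$ by $CA(\log t)^2$. Since $D$ decreases along incoming rays, $a(t,t/4)\lesssim A(\log t)$. This is the first claim.

\step{2} The wave zone. Let now $p=t-r\ge1$, $q=t+r$ and $\xi=p/q\le\frac45$, with $q$ large. Write
$$w=\sqrt r\,\vp=\sqrt p\,\Omega(p,\xi).$$
The energy bound and $\vp(t,t)=0$ give $|\vp|^2\lesssim\log(t/r)$, so $\Omega$ is bounded. In the variables $p$ and $s=1/q$, the equation reads
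$$\pa_p\pa_sw=(1-ps)^{-2}\,w\,\mathcal G\Big(\frac{2sw^2}{1-ps}\Big)$$
with $\mathcal G$ entire. The right hand side is $\sqrt p$ times a smooth function of $(\xi,\Omega)$. Integrating from $p=1$, we get by induction $|\pa_s^jw|\lesssim p^{j+1/2}$, that is $|\pa_\xi^j\Omega|\lesssim_j1$.

On the other hand, step 1 on $[p/2,q]$ and the Sobolev inequality in $t$ give $|\Omega|\lesssim\xi^{-C}A$ for $p$ large, where $A=A(\log p)$. Assume $A$ small, and let $\xi_0=A^{\delta/C}$. Interpolation gives $|\pa_\xi^j\Omega|\lesssim A^{1-2\delta}$ on $[\xi_0,\frac45]$. Taylor's formula at $\xi_0$, taken to high order, extends this bound to $(0,\frac45]$. Hence
\begin{equation}\label{wz}
\cN(\vp)=\xi^{3/2}n(p,\xi),\qquad|\pa_\xi^jn|\lesssim_jA(\log p)^2 .
\end{equation}
This is also true when $A$ is not small, in particular for bounded $p$.

\step{3} Conclusion. Let $\theta_*$ be the cut off of a fixed late window. By \eqref{duh}, $f_\tau$ is the sum of the forcing of that window and of $\pa_r\cP^{-1}((\theta_*-\theta_\tau)\cN(\vp)/r^2)(t,0)$. In the sense of finite parts,
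$$\pa_r\cP^{-1}S(t,0)=-\frac12\iint_{t'<t}S(t',r')\,r'^2\big((t-t')^2-r'^2\big)_+^{-3/2}dr'dt'.$$
The fixed window has a compactly supported source. Its forcing is $t^{-3}$ times a smooth function of $1/t$, and we put it into $\Psi_{\tau_0}$. We split the nonlinear source with $\chi(8r'/t')$.

We decompose the part $r'\le t'/4$ by a partition of unity in $\log t'$. For the piece $|\log t'-i|\le1$ with $i\le\tau-3$, the kernel $((t-t')^2-r'^2)^{-3/2}$ equals
$$y^3\big((1-t'y)^2-r'^2y^2\big)^{-3/2},$$
which is smooth. By \eqref{mom} and step 1, this piece gives its share of the integral in \eqref{past}, plus a term $\Pi_1e^i\Psi(e^iy)$ of the required form. The remaining pieces are bounded in number. By the proof of \eqref{ker}, they give their share of the integral, plus $O(A(\tau)^2)$. Replacing $\theta_*$ by ${\bf 1}_{t'>T_0}$ in the integral only changes $\Psi_{\tau_0}$.

On the part $r'\ge t'/8$ we have $\xi\le\frac79$, and $\theta_\tau=0$ on the support of the kernel. We absorb the cut offs into $n$. The kernel is $(t-p)^{-3/2}(t-q)_+^{-3/2}$. With $x=p/t$, the change of variables $q=p/\xi$ shows that this part contributes
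$$-\frac{\Pi_1}4\int\frac x{(1-x)^{3/2}}\Big(\int\xi\,n(p,\xi)\,(\xi-x)_+^{-3/2}d\xi\Big)dp .$$
By \eqref{wz}, the inner integral is $O(A(\log p)^2)$ in every $\mathcal C^j$ as a function of $x\ge0$. It vanishes for $x\ge\frac79$. We conclude by splitting the $p$ integral at the points $e^i$.
\end{proof}

\subsection{Taylor expansion}

\begin{lemma}\label{lemtaylor}
Let $\beta\ge0$ and $\kappa>0$, with no integer other than $\beta$ in $[\beta-2\kappa,\beta+2\kappa]$. Let $B(\tau)>0$ be such that $\log B+\beta\tau$ is $\kappa$-Lipschitz. Assume that $\bar a\lesssim A$ with $A$ tempered, and that $b+A^2\lesssim B$. Then there are constants $\alpha_n$ such that
$$f_\tau=\sum_{1\le n<\beta}\alpha_n\Pi_n+\alpha(\tau)\Pi_\beta+O(B(\tau)).$$
Let $\ell=1+\beta$ if $T<\infty$, and $\ell=1-\beta$ if $T=\infty$. The term $\alpha\Pi_\beta$ is absent unless $\ell\in\mathbb Z\setminus\{0,1\}$, and in that case
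\begin{equation}\label{alpha}
\alpha(\tau)=-\ell(\ell-1)\int_{\tau_0}^\tau b(s)e^{\beta s}ds+\sum_{i\le\tau}c_i,\qquad|c_i|\lesssim A(i)^2e^{\beta i}.
\end{equation}
\end{lemma}

\begin{proof}
Parametrize $t'$ by $s=\tau(t')$. Up to $O(B(\tau))$ and a change of $\Psi_{\tau_0}$, the first term of \eqref{past} is
$$-\Pi_1\int_{\tau_0}^{\tau-3}e^sb(s)H(e^sy)\,ds,$$
where $H(x)=2(1-x)^{-3}$ if $T<\infty$ and $H(x)=2x(1-x)^{-3}$ if $T=\infty$. The coefficient of $x^{n-1}$ in $H$ is $n(n+1)$, respectively $n(n-1)$.

Expand $H$ and the $\Psi_i$ at $0$. The power $x^{n-1}$ produces $e^{ns}\Pi_n$, and we keep the terms with $n\le\beta$. Let $n_1=\lfloor\beta\rfloor+1$. The remainder at the level $s$ is $O(B(s)e^{n_1(s-\tau)})$, and these remainders sum to $O(B(\tau))$. For $n<\beta$ the coefficient of $\Pi_n$ converges as $\tau\to\infty$, with a tail $O(B(\tau)e^{n\tau})$. For $n=\beta$ we obtain \eqref{alpha}. If $T=\infty$, there is no term with $n=1$.
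\end{proof}

\section{Integration of the law and proof of Theorem \ref{thm2}}\label{secrates}

Let $\nu=\liminf_{\tau\to\infty}|\log b|/\tau$. If $\nu=\infty$, we are in case (iii). Assume that $\nu<\infty$, and set
$$\ell=1+\nu\ \mbox{ if }T<\infty,\qquad\ell=1-\nu\ \mbox{ if }T=\infty,\qquad g=be^{\nu\tau}=\la\sigma^{-\ell}.$$
Then $\limsup\tau^{-1}\log g=0$. Fix $\kappa\in(0,\frac1{10}]$ such that no integer other than $\nu$ lies within $2\kappa$ of $\nu$. If $\nu>0$, we also require $\kappa\le\nu\delta_1/2$. For a function $h\ge0$ define the envelope
$$h^*(\tau)=\sup_{\tau'\ge\tau_0}h(\tau')e^{-\kappa|\tau-\tau'|}.$$
Its logarithm is $\kappa$-Lipschitz. We put $G=g^*$ and $B=Ge^{-\nu\tau}$.

The supremum defining $G(\tau)$ is attained at some point $\hat\tau$. This is a {\it contact point}, meaning that $g(\hat\tau)=G(\hat\tau)$, and
\begin{equation}\label{env}
G(\tau')=G(\hat\tau)e^{-\kappa|\tau'-\hat\tau|}\quad\mbox{for }\tau'\mbox{ between }\tau\mbox{ and }\hat\tau .
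\end{equation}
Since $ge^{\kappa\tau}$ is unbounded, $Ge^{\kappa\tau}\to\infty$. Therefore $\hat\tau\to\infty$ as $\tau\to\infty$.

\subsection{The scale controls the energy}

\begin{lemma}\label{lemcontrol}
We have $\bar a\lesssim B^{1-\delta_1}$ and
\begin{equation}\label{fexp}
f_\tau=\alpha(\tau)\sigma^{\ell-2}+O(B(\tau)).
\end{equation}
Here $\alpha=0$ unless $\ell\in\mathbb Z\setminus\{0,1\}$. In that case, for $|\tau'-\tau|\le1$,
\begin{equation}\label{dalpha}
\alpha(\tau')-\alpha(\tau)=-\ell(\ell-1)\int_\tau^{\tau'}g\,ds+O\big(G(\tau)e^{-\nu\tau/4}\big).
\end{equation}
\end{lemma}

\begin{proof}
\step{1} A first bound. Apply Lemma \ref{lemtaylor} with $\beta=0$, with $2\kappa$ in place of $\kappa$, and with $A=\bar a^*$. It gives $\|f_\tau\|_1\lesssim b^*+(\bar a^*)^2$. Let $\tau$ be large. If $(b^*)^{1-\delta_1}\le\bar a^*$ at $\tau$, then Lemma \ref{lemimp} applies with $\gamma=\delta_1/2$ and gives $\bar a\le\bar a^*/2$. So in all cases
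$$\bar a\le\max\big(\bar a^*/2,(b^*)^{1-\delta_1}\big)\quad\mbox{for }\tau\mbox{ large}.$$
Taking envelopes and using $b^*\gtrsim e^{-\kappa\tau}$, we get $\bar a^*\lesssim(b^*)^{1-\delta_1}$. If $\nu=0$, this is the required bound on $\bar a$. If $\nu>0$, it shows that $\nu_a=\liminf|\log\bar a|/\tau$ is positive.

\step{2} Proof of $\nu_a\ge\nu$. Assume that $0<\nu_a<\nu$, and choose $\beta\notin\mathbb Z$ with $\nu_a<\beta<\min(\nu,2\nu_a)$. Let $A=e^{-(\nu_a-\epsilon)\tau}$ with $\epsilon>0$ small. Lemma \ref{lemtaylor} gives
$$f_\tau=\sum_{n<\beta}\alpha_n\Pi_n+O(e^{-\beta\tau}).$$
Suppose that some $\alpha_n\ne0$, and take $n$ minimal. The conclusion of Lemma \ref{lemnondeg} then fails on the reference windows, where $c\asymp e^{-n\tau}$ and $b\lesssim e^{-\beta\tau}$. So its hypothesis on $a$ fails, which means that $\nu_a-\epsilon<(1-\delta_2)n$.

Thus in all cases $b+\|f_\tau\|_0\lesssim A^{1+2\gamma}$, with $\gamma>0$ independent of $\epsilon$. Lemma \ref{lemimp} gives $\bar a\lesssim A^{1+\gamma/200}$. For $\epsilon$ small this contradicts the definition of $\nu_a$.

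\step{3} Conclusion. If $\nu>0$, then $B\gtrsim e^{-(\nu+\kappa)\tau}$ and $(\nu+\kappa)(1-\delta_1)<\nu$. So $\bar a\lesssim B^{1-\delta_1}$ also in this case. Apply Lemma \ref{lemtaylor} with $\beta=\nu$ and $A=B^{1-\delta_1}$. By step 2 and Lemma \ref{lemforce} (i), $\|f_\tau\|_0\lesssim e^{-(\nu-\epsilon)\tau}$ for every $\epsilon>0$. Hence all the $\alpha_n$ vanish.
\end{proof}

\subsection{Quantization of the exponent}\label{secquant}

Let $\tau_k\to\infty$, $\rho_k=\sigma(\tau_k)$ and $m_k=B(\tau_k)$. Take $t_k=T$ and $J=(-\infty,0)$ if $T<\infty$. Take $t_k=0$ and $J=(0,\infty)$ if $T=\infty$. The time $\tau_k$ corresponds to $|x|=1$, and
\begin{equation}\label{growth}
\la_k(x)\le|x|^\ell\max(|x|,|x|^{-1})^\kappa .
\end{equation}
Assume that
\begin{equation}\label{cstar}
\frac{\alpha(\tau_k)}{G(\tau_k)L_k}\to c_*\in\RR .
\end{equation}
By Lemmas \ref{lemcontrol}, \ref{lempast} and \ref{lemforce} (ii), the sequence is then $\delta_1$-admissible on $J$ with force $c_*|x|^{\ell-2}$.

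Suppose that the $\tau_k$ are contact points and that $c_*=0$. By Proposition \ref{proplimit} (ii), every limit is affine and positive on $J$, with value $1$ at $|x|=1$. By \eqref{growth} and the choice of $\kappa$, this forces
\begin{equation}\label{neutral}
\ell\in\{0,1\},\qquad\la_k\to|x|^\ell .
\end{equation}
If $\ell$ were not an integer, we would have $\alpha=0$, and \eqref{neutral} would give a contradiction. So $\ell\in\mathbb Z$.

\subsection{The case $\ell\notin\{0,1\}$}

Here $\nu=|\ell-1|\ge1$ and $|\log B|\asymp\tau$.

\step{1} Size of $\alpha$. Since \eqref{neutral} fails, $G\lesssim|\alpha|/\tau$ at all large contact points. By \eqref{dalpha} and \eqref{env},
$$|\alpha(\tau)-\alpha(\hat\tau)|\lesssim G(\hat\tau)\lesssim|\alpha(\hat\tau)|/\hat\tau .$$
Hence for all large $\tau$
\begin{equation}\label{Gup}
G(\tau)\lesssim\frac{|\alpha(\tau)|}\tau e^{-\kappa|\tau-\hat\tau|/2}.
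\end{equation}
So $\alpha\ne0$, and $\alpha(\tau')=\alpha(\tau)(1+O(1/\tau))$ for $|\tau'-\tau|\le1$. In particular $\log|\alpha|=O(\log\tau)$.

By \eqref{fexp} and $\nu_a\ge\nu$, Lemma \ref{lemnondeg} applies to the reference windows with $c\asymp|\alpha|e^{-\nu\tau}$. It gives $G\gtrsim|\alpha|/\tau$. With \eqref{Gup} we obtain
$$G\asymp|\alpha|/\tau,\qquad|\tau-\hat\tau|\lesssim1,\qquad|\log B|=\nu\tau+O(\log\tau).$$

\step{2} Leading order. Let $\tau_k\to\infty$ be arbitrary. After extraction, \eqref{cstar} holds with $c_*\ne0$. Given $M$, there are contact points in $[\tau_k+M,\tau_k+M+C]$. We use them as base points in Proposition \ref{proplimit}.

The right endpoint $x_0$ of $J_0$ is either a double zero of $\mu$ or the right end of $J$. In the second case $\mu$ and $\mu'$ tend to zero there, by \eqref{growth}. In both cases
$$\mu(x)=c_*\int_x^{x_0}(x'-x)|x'|^{\ell-2}dx'.$$
So $c_*>0$, and $J_0$ contains the point $|x|=1$. As $M\to\infty$, the value of $\mu$ at this point tends to $c_*/(\ell(\ell-1))$. Thus $\alpha>0$ and
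\begin{equation}\label{lead}
g\sim\tilde g,\qquad\mbox{where}\quad\tilde g=\frac\alpha{\ell(\ell-1)\nu\tau}.
\end{equation}

\step{3} The logarithm. By \eqref{lead}, $\la$ now obeys the lower bound required in Proposition \ref{proplaw} (ii). We apply it on a bounded number of windows and use \eqref{fexp}. There are numbers $p_\tau,q_\tau$ such that on $[\tau,\tau+2]$
$$\la=\tilde g(\tau)\sigma^\ell\Big(1+O\Big(\frac{\log\tau}\tau\Big)\Big)+p_\tau+q_\tau\sigma .$$
Comparing $\tau$ and $\tau+1$ on the overlap gives
$$|p_{\tau+1}-p_\tau|+\sigma|q_{\tau+1}-q_\tau|\lesssim\tilde g\,\sigma^\ell\frac{\log\tau}\tau .$$
Both $\sigma^\ell$ and $\sigma^{\ell-1}$ decay exponentially in $\tau$, and $p_\tau,q_\tau\to0$. Summing from infinity, we get $g=\tilde g(1+O(\tau^{-1}\log\tau))$. Now \eqref{dalpha} reads
$$\log\alpha(\tau')-\log\alpha(\tau)=-\frac{\tau'-\tau}{\nu\tau}+O\Big(\frac{\log\tau}{\tau^2}\Big),\qquad|\tau'-\tau|\le1 .$$
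Hence $\alpha\tau^{1/\nu}$ has a positive limit, and $g\sim c\,\tau^{-1-1/\nu}$. This is case (ii) with $\ell\ne0$.

\subsection{The case $\ell\in\{0,1\}$}

Here $\alpha=0$, and $\ell=0$ only occurs for $T=\infty$.

\step{1} Slow variation. By \eqref{neutral}, $g(\hat\tau+x)/g(\hat\tau)\to1$ locally uniformly in $x$. If $|\tau-\hat\tau|\ge1$ with $\tau$ large, then moving $\hat\tau$ by one unit towards $\tau$ would increase $g(\hat\tau)e^{-\kappa|\tau-\hat\tau|}$. So $|\tau-\hat\tau|<1$. Therefore $B\asymp b$, and $g(\tau+x)/g(\tau)\to1$ locally uniformly in $x$.

Extend $\la$ by zero before $T_0$, and use \eqref{past} with $A=B^{1-\delta_1}$. Recall that $\Psi_i(0)=0$ if $T=\infty$. We obtain
\begin{equation}\label{memory}
f_\tau(t)=-2\int\frac{(1-\theta_\tau)\la(t')}{(t-t')^3}\,dt'+O(b^{3/2}).
\end{equation}
By Lemma \ref{lemforce} (ii), the same formula holds for windows $(t,c\,\sigma(t))$ with $c$ small and fixed.

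\step{2} A comparison function. Let $L=|\log b|$ and
$$\varpi=\frac1{2(L+\log2-1)}\ \mbox{ if }\ell=1,\qquad\varpi=\frac1L\ \mbox{ if }\ell=0 .$$
Fix a large $\tau$, freeze $b,L,\varpi$ at $\tau$, and dilate so that $\sigma(\tau)=1$. At the time $\tau'$, where $\sigma=\sigma(\tau')$, put
$$\mu=b\,\sigma^\ell e^{-\varpi(\tau'-\tau)}=b\,\sigma^p .$$
So $p=1+\varpi$ if $T<\infty$. If $T=\infty$, then $p=\ell-\varpi$, and we set $\mu=0$ for $t<0$.

If a function $\mu_1$ vanishes near $t$, then $\cL\mu_1''(t)=2\int_{t'<t}\mu_1(t')(t-t')^{-3}dt'$. Hence \eqref{memory} gives, for $\sigma$ in a compact subset of $(0,\infty)$,
\begin{equation}\label{resid}
\cR[\mu]=\cR_0+2\int\frac{(1-\theta)(\la-\mu)(t')}{(t-t')^3}\,dt'+O(b^{3/2}),
\end{equation}
$$\cR_0=\mu''\Big(\log\frac2\mu-\frac12\Big)+\cL\mu''-\frac{\mu'^2}{2\mu}.$$
Here we use that the expression $\cR$ is covariant under dilations. We claim that
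\begin{equation}\label{R0}
\cR_0=O(bL^{-1-\ell}).
\end{equation}

If $T<\infty$, then $\cL\mu''=\mu''(\log\sigma+O(\varpi))$, because $\int_0^\infty(1+x)^{-2}\log x\,dx=0$. Thus
$$\frac{\sigma^2\cR_0}{p\mu}=\varpi\Big(L+\log2-\frac12\Big)-\frac{1+\varpi}2+O(\varpi^2)=O(\varpi^2).$$

If $T=\infty$, then $\cL\mu=\mu(\log\sigma-H_p)$ with $H_p=\int_0^1\frac{1-x^p}{1-x}dx$. Differentiating twice, we find
$$\frac{\sigma^2\cR_0}\mu=p(p-1)\Big(L+\log2-\frac12-H_p+(1-p)\log\sigma\Big)+2p-1-\frac{p^2}2 .$$
For $\ell=1$ this equals $p\,(\frac12-\varpi(L+\log2-1))+O(\varpi^2)=O(\varpi^2)$. For $\ell=0$ it equals $\varpi L-1+O(\varpi)=O(\varpi)$. This proves \eqref{R0}.

\step{3} The sharp equation. We claim that
\begin{equation}\label{sharp}
\Delta(\tau):=\sup_{|x|\le1}\Big|\log\frac{g(\tau+x)}{g(\tau)}+\varpi(\tau)x\Big|\lesssim L(\tau)^{-2-\ell}.
\end{equation}
Otherwise $\Delta L^{2+\ell}$ is unbounded. It grows at most polynomially, so it tends to infinity along a sequence of points where it touches its own envelope. At such a point $\tau$, with $\Delta=\Delta(\tau)$,
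$$\Delta\gg L(\tau)^{-2-\ell},\qquad\Delta(\tau')+L(\tau')^{-2-\ell}\lesssim\Delta\,e^{|\tau'-\tau|/8}.$$
On a unit interval around $\tau'$, $\varpi$ varies by $O(L(\tau')^{-2-\ell}+\Delta(\tau'))$. Summing twice gives $|\log(\la/\mu)|\lesssim\Delta e^{|\tau'-\tau|/8}$. By slow variation, $\la+\mu\lesssim b\sigma^\ell e^{|\tau'-\tau|/8}$. Hence
\begin{equation}\label{wbound}
w=\frac{\la-\mu}{b\Delta}\quad\mbox{satisfies}\quad|w|\lesssim\sigma^\ell\max(\sigma,\sigma^{-1})^{1/4}.
\end{equation}
This also holds at the times $\tau'\le\tau_0+1$, where $\Delta e^{|\tau'-\tau|/8}\ge1$.

By \eqref{resid}, \eqref{R0} and \eqref{wbound}, $\cR[\mu]=o(b\Delta L)$ on compact sets of $\sigma$. Proposition \ref{proplaw} (i) shows that a subsequence of $w$ converges locally uniformly to an affine function of $\sigma\in(0,\infty)$. This limit vanishes at $\sigma=1$ and obeys \eqref{wbound}, so it is zero. But the definition of $\Delta$ gives $\sup_{|\log\sigma|\le1}|w|\gtrsim1$. This contradiction proves \eqref{sharp}.

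\step{4} Integration. If $\ell=1$, then $g=b$. Let $\Lambda=L+\log2-1$. By \eqref{sharp},
$$\Lambda(\tau+x)^2-\Lambda(\tau)^2=x+O(\Lambda^{-2}),\qquad|x|\le1 .$$
So $\Lambda^2=\tau+O(\log\tau)$ and $\Lambda=\sqrt\tau+o(1)$. Thus $b\sim2e^{-1}e^{-\sqrt\tau}$, which is case (i).

If $\ell=0$, then $g=\la$ and $L=\tau-\log g\sim\tau$. By \eqref{sharp}, first $\log g=O(\log\tau)$. Then $\varpi=\tau^{-1}+O(\tau^{-2}\log\tau)$, so $\log g+\log\tau$ converges. This is case (ii) with $\ell=0$.

Since $\la\sim\la_1$, Theorem \ref{thm2} is proved. \qed

\appendix

\section{Existence of flat rates}\label{app}

\begin{proposition}
Let $\mu\in\mathcal C^\infty(\RR)$ be nonincreasing, positive for $t<1$ and zero for $t\ge1$. There is a smooth localized solution of \eqref{wm} with $T=1$ and $\la_1\sim\mu$.
\end{proposition}

\begin{proof}
We may assume that $\mu$ is constant for $t\le-1$. The Landau--Kolmogorov inequality on $[t,t+1]$ gives $|\mu^{(j)}|\lesssim\mu^{1-\delta}$ for all $j$ and $\delta>0$. Let
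$$q(t,r)=\pi-2\arctan(\mu(t)/r).$$
For $j\ge1$ and $r\le2$ we have $|\pa_t^jq|\lesssim\mu^{-\delta}\min(\mu/r,r/\mu)\le r^{-\delta}$, and $\pa_t^jq$ vanishes for $|t|\ge1$. The function $u=q+\e$ solves \eqref{wm} if
$$(r\pa_r)^2\e-r^2\e_{tt}=\tfrac12\big(\sin(2q+2\e)-\sin2q\big)+r^2q_{tt}.$$
We solve this one dimensional wave equation in the variable $r\in[r_0,2]$, for $t\in\RR$, with zero Cauchy data at $r=r_0$. The nonlinearity is globally Lipschitz, so the solution exists. It is smooth and compactly supported in $t$.

Suppose that $(r\pa_r)^2w-r^2w_{tt}=Vw+S$ with $|V|\le1$, and let $\cE[w]=\int(r^2w_r^2+r^2w_t^2+w^2)dt$. The computation in step 1 of the proof of Lemma \ref{lempast} gives
$$\frac d{dr}\frac{\cE[w]^{1/2}}r\le\frac{\|S\|_{L^2(dt)}}{r^2}.$$
We claim that $\cE[\pa_t^j\e]^{1/2}\lesssim r^{2-\delta}$ for all $j$ and $\delta$, uniformly in $r_0$. For $j=0$ take $S=r^2q_{tt}$. For $j\ge1$ take $V=\cos2u$. Each term of $S$ other than $r^2\pa_t^{j+2}q$ is then bounded by some $|\pa_t^i\e|$ with $i<j$, times factors which are $O(r^{-\delta})$ by induction and the Sobolev inequality. So $\|S\|_{L^2}\lesssim r^{2-\delta}$ for every $\delta$, and the claim follows.

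Letting $r_0\to0$ along a subsequence, we get a smooth solution on $\RR\times(0,2]$ with $|\pa_t^j\e|\lesssim r^{3/2}$ for all $j$. For $t<1$, view $w=u/r$ as a radial function on $\RR^4$. It is locally bounded together with its time derivatives. It solves $\Delta w=w_{tt}+w^3\mathcal G(|x|^2w^2)$ for $x\ne0$, with $\mathcal G$ entire. The singularity at $x=0$ is removable, and elliptic regularity shows that $w$ is smooth.

Finally, modify $(u,u_t)(0)$ for $r\ge\frac32$ so that it equals $(\pi,0)$ for $r\ge2$. The resulting solution agrees with $u$ for $t+r\le\frac32$. It satisfies $u_r(t,0)=2/\mu(t)$ and $u(t,\mu(t)\cdot)\to Q$ as $t\to1$. So $T=1$, and $\la_1\sim\mu$ by \eqref{res} and Theorem \ref{thm1}.
\end{proof}

\end{document}
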